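\documentclass[a4paper,11pt,leqno]{article}
\usepackage{times,amsmath,amssymb,amsthm,enumitem,titlesec}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{topsep=3pt,itemsep=1pt,parsep=0pt}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\sK}{\mathsf K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fH}{\mathfrak H}
\newcommand{\hin}{\mathfrak h^{\rm in}}
\newcommand{\hout}{\mathfrak h^{\rm out}}
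\newcommand{\tphi}{\widetilde\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\title{\normalsize\textbf{THE CRITICAL LEVEL OF THE TWO-DIMENSIONAL\\ MASSIVE GAUSSIAN FREE FIELD}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-1.5cm}
\begin{abstract}
We locate the percolation transition for the level sets of the Gaussian free field on $\Z^2$ with mass $1/N$, as $N\to\infty$. On the cable system the critical level converges to $-\sqrt{\pi/8}$, that is, to minus one half of the Schramm--Sheffield height gap. On the lattice it converges to $\kappa-\sqrt{\pi/8}$ for a constant $\kappa>0$. This shift is the only macroscopic difference between the two models: in the same sample, the lattice level set at height $h+\kappa$ and the cable level set at height $h$ asymptotically make the same crossings. The transition is sharp uniformly in $N$. Box-crossing estimates hold at the limiting level, and at distance $\eps$ from it the correlation length lies between $cN\eps^{-1}$ and $N\eps^{-C}$. The proof rests on a self-duality which only emerges in the limit, and on a ratio limit theorem for pivotal edges.
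\end{abstract}
{\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

The critical point of a planar percolation model can typically be computed when a symmetry exchanges its two phases \cite{Kes80}. For the level sets of a centred Gaussian field $\varphi$ the obvious candidate is $\varphi\mapsto-\varphi$. It acts on levels by
\begin{equation}\label{eq:naive}
h\longmapsto -h,
\end{equation}
and it places the transition at $0$ for large classes of smooth fields \cite{MV}. For the Gaussian free field (GFF) on $\Z^2$, or on its cable system, \eqref{eq:naive} is not a duality, because a level set can fail to cross a rectangle without its complement crossing the other way.

Rodriguez and Zhang \cite{RZ} recently studied these two models with a small mass. They showed that the critical levels stay in a bounded window, and obtained a scaling law for levels far from that window. The transition itself, which takes place inside the window, was not resolved. We show here that as the mass vanishes, \eqref{eq:naive} is replaced on the cable system by the asymptotic duality
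\begin{equation}\label{eq:dual}
h\longmapsto -2\lambda-h,\qquad \lambda=\sqrt{\pi/8},
\end{equation}
that its fixed point is the limiting critical level, and that the lattice model is a translate of the cable model.

\subsection{Model and main results}
Let $\cE(f,g)=\sum_{\{x,y\}}(f_x-f_y)(g_x-g_y)$, the sum being over the edges of $\Z^2$, let $\cE(f)=\cE(f,f)$, and let $\Delta$ be the associated Laplacian. For real $N\ge1$, $\P_N$ is the law of the centred Gaussian field $\varphi$ with covariance $(-\Delta+N^{-2})^{-1}$. The cable field $\tphi$ extends $\varphi$ along each edge by an independent standard Brownian bridge of duration one. We write $h_*(N)$ for the infimum of the levels $h$ at which $\{\varphi\ge h\}$ almost surely has no infinite nearest-neighbour cluster, and $\tilde h_*(N)$ for its analogue for $\{\tphi\ge h\}$.

\medskip\noindent\textbf{Main results.}

\begin{theorem}\label{T:main}
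There is a constant $\kappa\in(0,\lambda]$ such that
\[
\lim_{N\to\infty}\tilde h_*(N)=-\lambda=-\sqrt{\pi/8}\qquad\text{and}\qquad\lim_{N\to\infty}h_*(N)=\kappa-\lambda .
\]
\end{theorem}

The second result explains both constants. For $Q=[-a,a]\times[-b,b]$, let $\gamma$ range over the left-right lattice crossings of $NQ$, and $\gamma'$ over its top-bottom crossings. Both are viewed as unions of cables, and side lengths are rounded down. Consider the \emph{crossing heights}
\[
T^{(1)}(Q)=\max_\gamma\min_\gamma\tphi,\qquad
T^{(2)}(Q)=\min_{\gamma'}\max_{\gamma'}\tphi-2\lambda,\qquad
T^{(3)}(Q)=\max_\gamma\min_{\gamma\cap\Z^2}\varphi-\kappa .
\]
We write $Q\succ Q'=[-a',a']\times[-b',b']$ if $a>a'$ and $b<b'$, so that $Q$ is strictly harder to cross. In that case $T^{(i)}(Q)\le T^{(i)}(Q')$ for each $i$.

\begin{theorem}\label{T:univ}
For all $Q\succ Q'$, all $i,j\in\{1,2,3\}$ and all $\eps>0$,
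\[
\lim_{N\to\infty}\P_N\big(T^{(i)}(Q)>T^{(j)}(Q')+\eps\big)=0 .
\]
\end{theorem}

The third result describes the transition. Let $h_c=-\lambda$ for the cable system and $h_c=\kappa-\lambda$ for the lattice. In either model, $q_L(h)$ denotes the probability that the level set at height $h$ crosses an $L\times3L$ rectangle in the short direction. Likewise $q^*_L(h)$ denotes the probability that it fails to cross it in the long direction.

\begin{theorem}\label{T:sharp}
The following hold for both models.
\begin{enumerate}[label=(\roman*)]
\item If $R\ge1$ and $|h-h_c|\le c/R$, then $q_{RN}(h)$ and $q^*_{RN}(h)$ lie in $[c,1-c]$ for all large $N$.
\item If $0<\eps<\lambda/2$, $N\ge N_0(\eps)$ and $L\ge\xi:=N\eps^{-C}$, then
\[
q_L(h_c+\eps)+q_L^*(h_c-\eps)\le C\exp\{-(L/\xi)^c\}.
\]
\end{enumerate}
\end{theorem}

\noindent\textbf{Discussion.} Up to a factor $1+O(N^{-2})$, the field of \cite{RZ} with parameter $N$ is twice ours with parameter $N/2$, and levels are measured there in units of the standard deviation. In that notation Theorem~\ref{T:main} reads
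\[
\sqrt{\log N}\;\tilde a_*\longrightarrow-\frac\pi2,\qquad \sqrt{\log N}\;a_*\longrightarrow-\frac\pi2\Big(1-\frac\kappa\lambda\Big).
\]
Previously both quantities were only known to lie in $[-C,0]$, with $\tilde a_*<0$ for each fixed $N$; see \cite[Proposition 3.1]{RZ} and \cite{Pre}.

The length scale in \cite{RZ} never exceeds $N$. Theorem~\ref{T:sharp} shows what happens beyond it: there is a further critical regime, in which the correlation length diverges as a power of $|h-h_c|$.

Theorem~\ref{T:univ} concerns a single sample of the field. The case $\{i,j\}=\{1,2\}$ is the duality \eqref{eq:dual}, and $\{i,j\}=\{1,3\}$ is a universality statement. The proof also covers the massless field in the bulk of a box. It shows that all three kinds of crossings are asymptotically determined by $\mathrm{SLE}_4$ level lines of the continuum GFF.

The constant $\kappa$ is an average of a local observable near a pivotal edge, see \eqref{eq:kappa}. We have no closed form for it. We expect that $\kappa<\lambda$, but we do not prove this.

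\subsection{Ideas of the proof}
There are three ingredients.

\smallskip\noindent\textbf{An emergent duality.} In a square with alternating boundary values $\pm\lambda$, the frontiers of $\{\tphi>-\lambda\}$ and of $\{\tphi<\lambda\}$ converge to the same level lines, by results of Aru, Lupu and Sep\'ulveda \cite{ALS1,ALS2}. We move this statement away from the boundary by adding large smooth functions to the field, which steer the crossings. In the bulk it no longer depends on boundary conditions or on the mass.

\smallskip\noindent\textbf{Sharpness by changing the mass.} At negative levels the cable model is a Poisson soup of loops and killed paths, and the level only governs the intensity of the latter. The influence of the loops must be controlled uniformly in $N$. We observe that a small change of level \emph{and} of $N$ increases the intensity of all long loops. A change of $N$ is harmless, since the self-dual point does not depend on it.

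\smallskip\noindent\textbf{Interpolation with boundedly many pivotals.} We deform the cable model into the lattice model. The derivative of a crossing height is then a local observable evaluated at a single edge, the \emph{bottleneck}. For the GFF, the expected number of pivotal boxes is bounded at every scale (Lemma~\ref{L:piv}). A qualitative ratio limit theorem at the bottleneck is therefore enough to show that the deformation is equivalent to a change of level. We prove that theorem by surgery, using Cameron--Martin shifts in place of crossing estimates.

\subsection{Related works and organisation}
The height gap is due to Schramm and Sheffield \cite{SS1,SS2}. Their lattice theorem concerns contour lines on triangulations, where a level set and its complement play symmetric roles. It relies on a mixing property at a point sampled from harmonic measure, and we do not use it. That lattice and cable crossings behave differently was shown by Ding, Wirth and Wu \cite{DWW} and by Bi, Gao and Li \cite{BGL}; Theorem~\ref{T:univ} identifies the difference. Limits of cable crossing probabilities with Dirichlet data are computed in \cite{LiuWu,KPS}. Massive loop soups and level lines are studied in \cite{Cam,Pap}, and tightness of two-sided crossing heights is proved in \cite{FX}. Lemma~\ref{L:piv} is a counterpart, for general local rules, of the four-arm upper bound of \cite{BGNQ} for the cable loop soup.

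Several of our methods are borrowed. Comparing two derivatives goes back to \cite{AG}, and interpolation between level-set models appears in \cite{DGRS}. Ratio limits at pivotal points and the separation of arms originate in \cite{Kes86,Kes87,GPS}, and incipient clusters were used to prove universality in \cite{DKKMO}. Counting good scales is standard for the continuum GFF, see \cite{GM}. Our use of the OSSS inequality follows \cite{DRT}.

\medskip\noindent\textbf{Organisation.} Section~\ref{S:facts} gathers tools. Section~\ref{S:crit} deduces Theorems~\ref{T:main} and~\ref{T:sharp} from Theorem~\ref{T:univ}. The latter is proved in Sections~\ref{S:dual} and~\ref{S:interp}, subject to Proposition~\ref{P:ratio}. That proposition is the technical core, and occupies Sections~\ref{S:piv} and~\ref{S:env}. The letters $c,C$ stand for positive constants whose value may vary. They never depend on $N$.

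\section{Useful facts}\label{S:facts}

We use the supremum norm, write $\Lambda_r(z)=z+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$, and round radii to integers. A function $f$ on $\R^2$ is evaluated on the lattice at $x/N$. A \emph{GFF in} a finite set $U$ is a field $\varphi=\psi+\fh$, where $\psi$ is the massless field vanishing off $U$ and $\fh$ is deterministic and harmonic in $U$. For a box or an annulus, $U$ is its interior. We write $\fH_Ug$ for the function which is harmonic in $U$ and equals $g$ elsewhere.

For $f$ supported in $U$, the Cameron--Martin formula states that
\begin{equation}\label{eq:CM}
\E[G(\varphi+f)]=\E\big[G(\varphi)\,e^{\cE(\varphi,f)-\cE(f)/2}\big].
\end{equation}
In particular the shift changes probabilities by at most $\cE(f)^{1/2}$. Under $\P_N$ the same holds with $\cE_N(f)=\cE(f)+N^{-2}\sum_xf_x^2$.

Let $V$ be a box or square annulus of diameter at most $AR$, whose $R$-neighbourhood lies in $U'\subset U$. Let $\cE_{U'}$ be the energy of the edges meeting $U'$. Then
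\begin{equation}\label{eq:osc}
(\osc_V\fH_{U'}g)^2\le C(A)\,\cE_{U'}(g),\qquad \E[\osc_V\fH_{U'}\psi]\le C(A).
\end{equation}
The first bound is the interior gradient estimate for harmonic functions. It shows that the increments of $\fH_{U'}\psi$ near $V$ have bounded variance, and the second bound follows by the mean value inequality. By Gaussian concentration, $\osc_V\fH_{U'}\psi$ has uniformly Gaussian tails.

We use two exact properties of the cable field in $U$ with non-negative boundary values. Edges joining two boundary vertices are disregarded.
\begin{itemize}
\item[(E)] If the boundary values are $u\ge0$, then $\{\tphi>0\}$ contains a Poisson cloud of boundary-to-boundary random walk excursions. Those from $x$ to $y$ have intensity $\frac12u_xu_y$ times the excursion measure \cite[Propositions 2.4 and 2.5]{ALS2}.
\item[(C)] If the boundary values are $u+u'$, with $u,u'\ge0$ of disjoint supports, then the two supports are not connected in $\{\tphi>0\}$ with probability $\exp\{2\cE(\fH_Uu,\fH_Uu')\}$ \cite{LW}.
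\end{itemize}

\noindent\textbf{Cells and nets.} For an integer $\ell\ge1$ and $z\in\Z^2$, fix a bump $b_{z,\ell}$ with values in $[0,1]$, equal to $1$ on $\Lambda_{3\ell}(z)$ and to $0$ off $\Lambda_{4\ell}(z)$, with $|\Delta b_{z,\ell}|\le C\ell^{-2}$. Its energy lies in $[c,C]$. Let $X_{z,\ell}(\varphi)$ be the least $M$ such that $|\cE(\varphi,b_{z,\ell})|\le M$ and $\Lambda_{2\ell}(z)\setminus\Lambda_\ell(z)$ contains two circuits around $z$: one along whose edges $\tphi\ge-M$, and one at whose vertices $\varphi\le M$.

\begin{lemma}\label{L:cell}
Adding a function $g$ to the field changes $X_{z,\ell}$ by at most $C\sup_{\Lambda_{5\ell}(z)}|g|$. For each $A$, the laws of $X_{z,\ell}(\psi)$ with $\Lambda_{10\ell}(z)\subset U\subset\Lambda_{A\ell}(z)$ form a tight family.
\end{lemma}
\begin{proof}
The first claim holds because $\sum|\Delta b_{z,\ell}|\le C$. The harmonic extension of $\psi$ into $\Lambda_{10\ell}(z)$ is tight on $\Lambda_{5\ell}(z)$, by \eqref{eq:osc} and since its variance at $z$ is at most $C(A)$. So we may take $U=\Lambda_{10\ell}(z)$. By the invariance principle, the excursions containing a circuit in the annulus have mass at least $c$. By (E), the first circuit is then missing with probability at most $e^{-cM^2}$, and so is the second by symmetry. Finally, $\cE(\psi,b_{z,\ell})$ has variance $\cE(b_{z,\ell})\le C$.
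\end{proof}

We call $\Lambda_\ell(z)$, $z\in\ell\Z^2$, a \emph{cell}. Circuits around neighbouring cells intersect. Hence the circuits around a connected family of cells form a connected set, which we call a \emph{net}. Any path of diameter more than $4\ell$ which visits one of these cells meets the net. By Lemma~\ref{L:cell} and symmetry, a bounded family of cells carries, with probability close to one when $M$ is large, a net on which $\tphi\ge-M$ and a net on which $\tphi\le M$.

\medskip\noindent\textbf{The reference measure.} For $D=(-\mathsf L,\mathsf L)^2$, let $\P^D_N$ be the law of the GFF in $ND$ with boundary values $\lambda$ on the vertical sides and $-\lambda$ on the horizontal sides.

\begin{lemma}\label{L:mass}
\begin{enumerate}[label=(\roman*)]
\item If $A_N$ depends on the cable field in $ND/2$ and $\P_N^D(A_N)\to0$, then $\P_N(\tphi+h\in A_N)\to0$ for every $h\in\R$.
\item If $L\ge N$, $A$ depends on the cable field in $\Lambda_L$ and $B$ on the cable field off $\Lambda_{3L}$, then $|\P_N(A\cap B)-\P_N(A)\P_N(B)|\le Ce^{-cL/N}$.
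\end{enumerate}
\end{lemma}
\begin{proof}
In a box, write $\varphi=\psi'+\eta$ under $\P_N$. Here $\psi'$ is the massive field with zero boundary values, and $\eta$ is independent of $\psi'$ and solves $\Delta\eta=N^{-2}\eta$. At distance $d\ge cN$ from the boundary, $\E_N[\eta_x^2]\le\max_y\E_N[\varphi_x\varphi_y]\le Ce^{-cd/N}$, where $y$ ranges over the boundary. For a cut-off function $\chi$ supported inside the box, summation by parts gives $\cE_N(\chi\eta)=\sum_{\{x,y\}}\eta_x\eta_y(\chi_x-\chi_y)^2$.

For (ii), use the box $\Lambda_{3L}$ and a smooth $\chi$ equal to $1$ on $\Lambda_L$ and to $0$ off $\Lambda_{2L}$. Then $\E_N[\cE_N(\chi\eta)]\le Ce^{-cL/N}$, and the claim follows from \eqref{eq:CM}.

For (i), use the box $ND$. The density of $\psi'$ with respect to $\psi$ has second moment $\prod_i(1+a_i)(1+2a_i)^{-1/2}\le\exp\{\sum_ia_i^2\}$. Here $1/(N^2a_i)$ are the Dirichlet eigenvalues, so $a_i\le C/i$ and the second moment is bounded. On $ND/2$, the field $\varphi+h$ agrees with $\psi'+\fh+\chi(\eta+h-\fh)$, where $\fh$ is the mean under $\P^D_N$ and $\chi=1$ on $ND/2$. The last term has tight energy, and \eqref{eq:CM} concludes.
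\end{proof}

By the existence of nets and Lemma~\ref{L:mass}(i), all crossing heights are tight, under both $\P_N$ and $\P_N^D$.

\section{The critical level}\label{S:crit}

In this section we admit Theorem~\ref{T:univ} and prove Theorems~\ref{T:main} and~\ref{T:sharp}. We view both models as bond percolation: an edge is open at level $h$ if $\tphi\ge h$ all along it, respectively if $\varphi\ge h$ at both its ends. These measures are invariant under the symmetries of $\Z^2$ and positively associated, and so are their planar duals.

By \eqref{eq:CM}, changing the level by $\eps$ changes the probability of an event in $\Lambda_{RN}$, $R\ge1$, by at most $CR\eps$. Theorem~\ref{T:univ} therefore gives, for $Q\succ Q'$ and all $h,i,j$,
\begin{equation}\label{eq:comp}
\P_N(T^{(i)}(Q)\ge h)\le\P_N(T^{(j)}(Q')\ge h)+o(1).
\end{equation}
Moreover, if $Q^\perp$ is $Q$ rotated by a right angle, the symmetry $\tphi\mapsto-\tphi$ shows that
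\begin{equation}\label{eq:sym}
T^{(2)}(Q)+\lambda\ \text{ has the law of }\ -\big(T^{(1)}(Q^\perp)+\lambda\big).
\end{equation}

\subsection{Box-crossing}
We use the theorem of K\"ohler-Schindler and Tassion \cite[Theorem 1]{KST}. For each aspect ratio, it provides a homeomorphism of $[0,1]$ with the following property. For every invariant, positively associated bond percolation on $\Z^2$, the probability of crossing a rectangle the long way is at least the image of the probability of crossing it the short way.

\begin{proof}[Proof of Theorem~\ref{T:sharp}(i)]
Let $Q=[-a,a]\times[-b,b]$ and let $S$ be the centred square of side $a+b$. By \eqref{eq:sym}, the probabilities $\P_N(T^{(j)}(S)\ge-\lambda)$, $j=1,2$, add up to one. If $a>b$ then $Q\succ S$, and \eqref{eq:comp} gives $\P_N(T^{(i)}(Q)\ge-\lambda)\le\frac12+o(1)$ for all $i$. If $a<b$ then $S\succ Q$, and we get the reverse inequality.

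At level $h_c$, both the model and its dual thus cross rectangles the short way with probability at least $\frac12-o(1)$. By \cite{KST} they cross them the long way with probability at least $c$, where $c$ does not depend on $R$. This persists for $|h-h_c|\le c/R$.
\end{proof}

By positive association, annuli at scale $RN$ contain dual circuits with probability at least $c$. Using well-separated annuli between the scales $\sqrt{rR}\,N$ and $RN$, together with Lemma~\ref{L:mass}(ii), we obtain
\begin{equation}\label{eq:arm}
\limsup_{N\to\infty}\P_N\big(\Lambda_{rN}\leftrightarrow\partial\Lambda_{RN}\text{ in }\{\tphi\ge-\lambda\}\big)\le C(r/R)^c,\qquad1\le r\le R.
\end{equation}

\subsection{Sharp threshold}
The next estimate only concerns the cable system, on one side of the self-dual point. The other cases will follow from \eqref{eq:comp}.

\begin{proposition}\label{P:sharp}
For every rectangle $Q$, all $0<\eps<\lambda/2$ and all $R\ge\eps^{-C(Q)}$,
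\[
\limsup_{N\to\infty}\P_N\big(T^{(1)}(RQ)\ge-\lambda+\eps\big)\le1/R .
\]
\end{proposition}

We first recall the isomorphism theorem of Lupu \cite{Lup}, in the form of \cite{Szn} and \cite[Theorem 1.1]{DPR}. For a path $\gamma$ of the cable diffusion, let $t(\gamma)$ be its total local time at vertices. Let $\mu_{\rm loop}$ be the loop measure without killing, and let $P_x^t$ be the law of the diffusion started at $x$ and run until this local time equals $t$. Set
\[
\Theta_{N,u}=e^{-t(\gamma)/N^2}\Big(\tfrac12\mu_{\rm loop}+uN^{-4}\sum_{x\in\Z^2}\int_0^\infty P_x^t\,dt\Big).
\]
The second term is the intensity of random interlacements at level $u$ for the killed walk. We call its paths \emph{worms}. Given a Poisson process of paths, declare an edge open if the total occupation field is positive all along it. For intensity $\Theta_{N,u}$ and $h=-\sqrt{2u}$, there is a coupling with $\P_N$ in which the open edges are those on which $\tphi\ne h$, and $\tphi>h$ on every cluster visited by a worm.

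\begin{proof}[Proof of Proposition~\ref{P:sharp}]
Let $u=(\lambda-\eps)^2/2$ and $\Theta=\Theta_{N,u}$. Choose $\delta=c\eps$ such that $u':=(1+\delta)^4u\le\lambda^2/2-c\eps$, and let $N'=(1+\delta)N$ and $\Theta'=\Theta_{N',u'}$. Since $u'N'^{-4}=uN^{-4}$,
\begin{equation}\label{eq:dom}
\Theta'=e^{t(\gamma)(N^{-2}-N'^{-2})}\,\Theta\ \ge\ \big(1+\delta\,t(\gamma)/N^2\big)\,\Theta .
\end{equation}
By Beurling's estimate, the worms hitting a connected set of diameter $dN$, $d\ge1$, have mass at least $cd$ per unit of $u$. Raising $u'$ to $\lambda^2/2$ thus attaches a worm to a given cluster of diameter at least $N/\eps$ with probability at least $c$. That cluster then lies in $\{\tphi>-\lambda\}$. Consequently \eqref{eq:arm} also holds for the Poisson process of intensity $\Theta'$, provided $R-r\ge1/\eps$.

Assume $R\ge\eps^{-2}$. Fix a constant $A$ such that $\cA=\{\Lambda_{RN}\leftrightarrow\partial\Lambda_{ARN}\}$ has probability at most $\frac12$ under $\Theta'$ for large $N$. Let $\ell=(\log R)^2$. Call a path \emph{short} if its diameter is at most $N$. Call it \emph{long} if its diameter lies in $(N,\ell N]$ and $t(\gamma)\ge N^2/\ell$. By Gaussian heat kernel bounds, the remaining paths that meet $\Lambda_{ARN}$ have $\Theta$-mass at most $CR^2\ell e^{-c\ell}$ for large $N$. We discard them.

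For $0\le s\le\delta/\ell$, let $\Theta_s$ equal $\Theta$ on short paths and $(1+s)\Theta$ on long paths. Then $\Theta_s\le\Theta'$ by \eqref{eq:dom}. Let $p(s)\le\frac12$ be the probability of $\cA$ under $\Theta_s$. Assign each path to a point of $N\Z^2$ within distance $N$ of it. Russo's formula gives $p'(s)=\sum_zI_z$, where $I_z$ is the integral, over long paths $\gamma$ assigned to $z$ and against $\Theta$, of the probability that $\cA$ fails but occurs once $\gamma$ is added.

We regard the short paths at $z$ as one variable and the long paths at $z$ as another. The OSSS inequality \cite{OSSS}, in the form of \cite[Section 2.3]{DRT}, states that $p(1-p)\le\sum_i\delta_i\,{\rm Inf}_i$. Here $\delta_i$ is the probability that a given algorithm determining $\cA$ reveals variable $i$, and ${\rm Inf}_i$ is the probability that resampling this variable changes the outcome.

Our algorithm picks $r$ uniformly in $[RN,ARN]$ and explores the clusters meeting $\partial\Lambda_r$. It reveals the variables at $z$ only if $\Lambda_{3\ell N}(z)$ is connected to $\partial\Lambda_r$. With probability at least $1-CR^{-1/2}$, the distance from $z$ to $\partial\Lambda_r$ exceeds $2\sqrt RN$. By the arm bound under $\Theta'$, we get $\delta_i\le CR^{-c}$.

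The long paths at $z$ have total mass at most $C$, so thinning them produces a law with bounded density. Applying Russo's formula to the thinning parameter shows that their influence is at most $CI_z$.

Suppose next that resampling the short paths at $z$ changes the outcome, and consider whichever of the two configurations is not in $\cA$. In it, both $\Lambda_{RN}$ and $\partial\Lambda_{ARN}$ are connected to $\Lambda_{3N}(z)$. Adding a long worm which contains a circuit in $\Lambda_{4N}(z)\setminus\Lambda_{3N}(z)$ makes $\cA$ occur. Such worms, confined to $\Lambda_{5N}(z)$, have mass at least $c$. Hence this influence is at most $C\sum_{|z'-z|\le6N}I_{z'}$.

Altogether $p'\ge cR^cp$ on $[0,\delta/\ell]$, so $p(0)\le\exp\{-cR^c\eps/\ell\}$. The set $\{\tphi>-\lambda+\eps\}$ is contained in the configuration of intensity $\Theta$. The probability that it realises $\cA$ is thus at most $\exp\{-cR^c\eps/\ell\}+CR^2\ell e^{-c\ell}$. Finally, a crossing of a suitable constant multiple of $RNQ$ implies one of boundedly many translates of $\cA$. The claim follows upon renaming $R$.
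\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:sharp}(ii) and~\ref{T:main}]
Let $q_L$ stand for $q_L(h_c+\eps)$ or $q_L^*(h_c-\eps)$, in either model. By \eqref{eq:comp} and \eqref{eq:sym}, each of these four quantities at $L=RN$ is at most $\P_N(T^{(1)}(RQ)\ge-\lambda+\eps)+o(1)$ for a fixed rectangle $Q$. With $R=\eps^{-C}$, we get $q_{RN}\le2/R$ for $N\ge N_0(\eps)$.

Let $20L\le L'\le400L$. A short crossing at scale $L'$, primal or dual, produces short crossings of two $L\times3L$ rectangles at distance at least $10L$, chosen from a bounded family. By Lemma~\ref{L:mass}(ii),
\[
q_{L'}\le C\big(q_L^2+e^{-cL/N}\big).
\]
If the exponent in $R=\eps^{-C}$ is large enough, iterating from $L=RN$ proves Theorem~\ref{T:sharp}(ii).

At level $h_c+\eps$, it follows that there is no infinite cluster. At level $h_c-\eps$, the Borel--Cantelli lemma shows that only finitely many dual circuits surround the origin, so there is an infinite cluster. This proves the two limits. The bound $\kappa\le\lambda$ follows from $h_*(N)\le0$ \cite[Proposition 3.1]{RZ}, and $\kappa>0$ from \eqref{eq:kappa} below.
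\end{proof}

\section{Self-duality on the cable system}\label{S:dual}

In this section and the next we work under $\P=\P_N^D$, with $D$ so large that all rectangles lie in the interior of $D/2$. A sequence of events is \emph{macroscopic} if, as $N\to\infty$, its indicators can be approximated in $L^1$, to any given accuracy, by a fixed bounded continuous function of finitely many variables $\cE(\varphi,f_i)$ with $f_i\in C_c^\infty(D)$.

\begin{proposition}\label{P:dual}
Let $Q_1\succ Q_2$ and $\eta>0$. There are macroscopic events $A_N$ such that, for $i=1,2$ and all large $N$,
\[
\P\big(T^{(i)}(Q_1)>-\lambda,\ A_N^c\big)+\P\big(T^{(i)}(Q_2)<-\lambda,\ A_N\big)\le\eta .
\]
\end{proposition}

We prepare the proof with two lemmas. The first one controls the field near the boundary. By symmetry it also holds for the opposite sides, and for $\{\tphi<\lambda\}$ with horizontal and vertical sides exchanged.

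\begin{lemma}\label{L:bdry}
Fix a small $\delta_0>0$. With probability tending to one as $N\to\infty$ and then $\delta\to0$:
\begin{enumerate}[label=(\alph*)]
\item $\{\tphi>-\lambda\}$ contains a path which starts on the left side, stays within $\delta_0N$ of its midpoint, and reaches distance $\delta N$ from the boundary;
\item $\{\tphi>-\lambda\}$ contains no path from $\Lambda_{\delta N}(x_0)$ to $\partial\Lambda_{\delta_0N}(x_0)$, where $x_0$ is the midpoint of the top side.
\end{enumerate}
\end{lemma}
\begin{proof}
The field $\tphi+\lambda$ has boundary values $2\lambda$ and $0$. The excursions realising (a) have mass at least $c\delta_0/\delta$, so (a) follows from (E).

For (b), let $I_1$ be the part of the top side within $3\delta N$ of $x_0$, and $I_2$ the part at distance between $\delta_0N/2$ and $\delta_0N$ from $x_0$. Raise the boundary values by $1$ on $I_1\cup I_2$, which can only help the path in question. By (E), for each $j$ there is, with probability at least $c$, an excursion with both ends in $I_j$ that separates $\Lambda_{\delta N}(x_0)$ from $\partial\Lambda_{\delta_0N}(x_0)$. These two excursions and the path connect $I_1$ to the rest of the support of the boundary values. By (C), such a connection has probability at most $C\delta/\delta_0$. We conclude by positive association.
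\end{proof}

Let $E^+$ be the event that $\{\tphi>-\lambda\}$ connects the vertical sides of $ND$. Let $E^-$ be the event that $\{\tphi<\lambda\}$ connects its horizontal sides.

\begin{lemma}\label{L:square}
The events $E^+$ are macroscopic, and $\P(E^+\triangle(E^-)^c)\to0$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the continuum GFF in $D$ with the same boundary values. We use the following known facts.

First, the level lines of $\Phi$ issued from the corners are two disjoint simple curves which are determined by $\Phi$, pair the corners, and otherwise stay in $D$. They cut $D$ into three components, in each of which the boundary value is $\lambda$ or $-\lambda$. The first passage set $\mathbb A$ of level $-\lambda$ is determined by $\Phi$, and it does not enter the components with value $-\lambda$. See \cite{SS2,ALS1}, \cite[Section 5]{ALS2} and \cite[Section 2.5]{KPS}.

Second, let $\mathbb A_N$ be the union of the boundary and of the components of $\{\tphi\ge-\lambda\}$ meeting it. After rescaling, $(\varphi,\mathbb A_N)$ converges in law to $(\Phi,\mathbb A)$, with the Hausdorff topology for the sets \cite[Proposition 4.7]{ALS2}.

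Couple the fields so that $\varphi\to\Phi$ almost surely. Since $\mathbb A$ is a function of $\Phi$, we have $\mathbb A_N\to\mathbb A$ in probability, and similarly for $-\varphi$. Let $\mathsf E$ be the event that the two vertical sides border the same component. On $\mathsf E^c$ there is a curve in $D\setminus\mathbb A$ joining the midpoints of the horizontal sides. For large $N$, a crossing realising $E^+$ can meet this curve only near its endpoints. Lemma~\ref{L:bdry}(b) then gives $\P(E^+\setminus\mathsf E)\to0$. By symmetry, $\P(E^-\cap\mathsf E)\to0$.

Now apply (C) to $\tphi+\lambda$. Mapping the corners conformally to $-1,0,1,\infty$, the cross energy converges to
\[
-\frac{(2\lambda)^2}\pi\int_{-1}^0\int_1^\infty\frac{dy\,dx}{(y-x)^2}=-\frac{\log2}2 .
\]
Hence $\P(E^+)=\P(E^-)\to\frac12$. Together with the two inclusions, this forces $\P(E^+\triangle\mathsf E)\to0$ and $\P(E^-\triangle\mathsf E^c)\to0$. As $\mathsf E$ is a function of $\Phi$, the lemma follows.
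\end{proof}

For $Q_1=[-a,a]\times[-b,b]\succ Q_2=[-a',a']\times[-b',b']$, consider the arms
\[
S^+=\{|x|\ge a,\ |y|\le b\},\qquad S^-=\{|x|\le a',\ |y|\ge b'\}.
\]
A \emph{guide} for $(Q_1,Q_2)$ on a compact set $V\subset D$ is a function $f\in C_c^\infty(D)$ such that $f=\pm1$ near $S^\pm\cap V$, $f\ge0$ near $Q_1\cup S^+$, and $f\le0$ near $Q_2\cup S^-$. Guides exist, because $S^+$ is at positive distance from $Q_2\cup S^-$, and $S^-$ from $Q_1\cup S^+$.

\begin{proof}[Proof of Proposition~\ref{P:dual}]
Let $\delta_0<\min(a',b)/2$, and choose $\delta$ so small that all versions of Lemma~\ref{L:bdry} hold with probability at least $1-\eta/10$. Let $f$ be a guide on the set $V$ of points at distance at least $\delta/2$ from $\partial D$. Use cells of size a small multiple of $N$, and take $M$ large. With probability at least $1-\eta/10$, each component of $S^+\cap V$ then carries a net on which $\tphi+Mf>\lambda$, and each component of $S^-\cap V$ a net on which $\tphi+Mf<-\lambda$.

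Let $A_N$ be the event that $E^+$ occurs for $\tphi+Mf$. By Lemma~\ref{L:square} and \eqref{eq:CM}, it is macroscopic. Up to probability $o(1)$, it is also the event that $E^-$ fails for $\tphi+Mf$. We argue on the two good events above.

Suppose $T^{(1)}(Q_1)>-\lambda$. The corresponding crossing of $Q_1$, the nets in $S^+$ and the paths of Lemma~\ref{L:bdry}(a) all lie where $f\ge0$. Together they realise $A_N$.

Suppose $A_N$ occurs, and take a piece of the crossing which traverses the strip $\{|x|\le a'\}$, where $f\le0$. It cannot visit $S^-\cap V$, because of the nets. It cannot run between $V$ and the top or bottom side, by Lemma~\ref{L:bdry}(b). So it crosses $Q_2$, and $T^{(1)}(Q_2)\ge-\lambda$.

The same two arguments apply to $E^-$, with signs and directions exchanged. They show that $T^{(2)}(Q_2)<-\lambda$ implies $E^-$ for $\tphi+Mf$, and that this event implies $T^{(2)}(Q_1)\le-\lambda$.
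\end{proof}

\section{From the cable system to the lattice}\label{S:interp}

We now complete the proof of Theorem~\ref{T:univ}, subject to Proposition~\ref{P:ratio}. Attach to the edges independent exponential \emph{marks} $Y_e$ of mean $\frac12$. A \emph{rule} is a family $(s_e,\theta_e)\in[0,1]\times\R$. It gives the edge $e=\{x,y\}$ the height
\begin{equation}\label{eq:tau}
\tau_e=\frac{\varphi_x+\varphi_y}2-\sqrt{\Big(\frac{\varphi_x-\varphi_y}2\Big)^2+s_e^2Y_e}\;+\theta_e ,
\end{equation}
and $e$ is open at level $h$ if $\tau_e\ge h$. A bridge from $u>0$ to $v>0$ stays positive with probability $1-e^{-2uv}$. So the rule $(1,0)$ gives the minimum of $\tphi$ on $e$, and we couple marks and bridges accordingly. The rule $(0,0)$ gives $\varphi_x\wedge\varphi_y$.

The height $\tau_e$ is increasing in $\varphi$ and commutes with the addition of constants. From now on, shifts of $\varphi$ are performed with the marks fixed, and Lemma~\ref{L:cell} is unaffected. For any rule, a net on which $\tphi$ is high enough is open. If the vertices of a net are low enough, all incident edges are closed, and their duals form a connected dual set.

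Let $T=T(Q;s,\theta)$ be the highest level at which $NQ$ has an open left-right crossing. If all $s_e>0$, there is almost surely a unique edge $e^*$ with $\tau_{e^*}=T$, the \emph{bottleneck}. It is pivotal at level $T$. Put
\[
F_e=-\partial\tau_e/\partial s_e\in[0,\sqrt{Y_e}\,].
\]
Rules will be given by functions on $D$, evaluated at $e/N$.

\begin{proposition}\label{P:ratio}
There is a bounded continuous function $\varkappa:(0,1]\to(0,\infty)$, not depending on $D$ or $Q$, with the following property. Let $\Psi$ be continuous with compact support in $\mathrm{int}(Q)\times\R$. If the rules $(s_N,\theta_N)$ converge uniformly to continuous functions $(s,\theta)$ with $s>0$, then
\begin{equation}\label{eq:ratio}
\E\Big[\Psi(e^*/N,T)\,\big(F_{e^*}-\varkappa(s(e^*/N))\big)\Big]\longrightarrow0 .
\end{equation}
Moreover, for large $N$, the expectation $\E[|\Psi(e^*/N,T)|F_{e^*}^2]$ is bounded uniformly over all rules with $s_e>0$ and $|\theta_e|\le A$, for each $A$.
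\end{proposition}

The constant of Theorem~\ref{T:main} is
\begin{equation}\label{eq:kappa}
\kappa=\kappa(0)>0,\qquad\text{where }\ \kappa(s)=\int_s^1\varkappa(s')\,ds' .
\end{equation}
We keep the cable rule near the boundary of $Q$ and deform it inside, compensating with the level. Fix $\chi\in C_c^\infty(\mathrm{int}\,Q)$ with values in $[0,1]$, and a continuous function $\theta$. For $t\in[0,1]$, let
\[
s_t=1-t\chi,\qquad T_t=T\big(Q;s_t,\theta-\kappa(s_t)\big).
\]

\begin{lemma}\label{L:interp}
If $g\ge0$ is smooth, $g'$ has compact support and the events $A_N$ are macroscopic, then $\E[g(T_1);A_N]-\E[g(T_0);A_N]\to0$.
\end{lemma}
\begin{proof}
The map $t\mapsto T_t$ is Lipschitz. For $t<1$ it almost surely has derivative $\chi(F_{e^*}-\varkappa(s_t))$, with $\chi$ and $s_t$ evaluated at $e^*/N$. Hence
\[
\E[g(T_1)]-\E[g(T_0)]=\int_0^1\E\big[g'(T_t)\,\chi\,\big(F_{e^*}-\varkappa(s_t)\big)\big]\,dt .
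\]
This tends to $0$ by Proposition~\ref{P:ratio} and dominated convergence.

For $f\in C_c^\infty(D)$, adding $f$ to the field changes $T_t$ as adding $f$ to $\theta$ does, up to $O(1/N)$. Since $\theta$ was arbitrary, \eqref{eq:CM} gives $\E[(g(T_1)-g(T_0))e^{\cE(\varphi,f)}]\to0$ for all such $f$. By convergence of Laplace transforms, $e^{\cE(\varphi,f)}$ can be replaced by any bounded continuous function of finitely many $\cE(\varphi,f_i)$. It can therefore be replaced by $1_{A_N}$.
\end{proof}

Suppose that the interior of $Q$ contains $Q_1\succ Q_2$, and let $f$ be a guide for $(Q_1,Q_2)$ on $Q$. Given $\eta$ and $A$, for $M$ large enough we have, for all large $N$ and all rules with $|\theta'|\le A$,
\begin{equation}\label{eq:loc}
\P\big(T(Q_1;s,\theta')\le T(Q;s,\theta'+Mf)\le T(Q_2;s,\theta')\big)\ge1-\eta .
\end{equation}
Indeed, the two outer heights are tight. Open nets in $S^+$ extend an open crossing of $Q_1$ to the vertical sides of $Q$. Closed nets in $S^-$ extend a vertical dual crossing of $Q_2$ to the horizontal sides.

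\begin{proof}[Proof of Theorem~\ref{T:univ}]
Let $Q_0\succ Q_1\succ Q_2\succ Q_3$, where $Q_0$ and $Q_3$ are the rectangles of the statement. Let $A_N$ be given by Proposition~\ref{P:dual}. Choose $Q$ containing all four rectangles in its interior, and $\chi=1$ on their union. There, the rule $(s_t,-\kappa(s_t))$ defines $T^{(1)}$ when $t=0$ and $T^{(3)}$ when $t=1$.

Take $\theta=Mf$, with $f$ a guide for $(Q_0,Q_1)$. By \eqref{eq:loc}, Lemma~\ref{L:interp}, \eqref{eq:loc} again and Proposition~\ref{P:dual}, for large $N$,
\begin{align*}
\P\big(T^{(3)}(Q_0)>-\lambda+\eps,A_N^c\big)&\le\P(T_1>-\lambda+\eps,A_N^c)+\eta\le\P(T_0>-\lambda,A_N^c)+2\eta\\
&\le\P\big(T^{(1)}(Q_1)>-\lambda,A_N^c\big)+3\eta\le4\eta .
\end{align*}
A guide for $(Q_2,Q_3)$ gives in the same way $\P(T^{(3)}(Q_3)<-\lambda-\eps,A_N)\le4\eta$. The corresponding bounds for $i=1,2$ follow from Proposition~\ref{P:dual} and monotonicity. As $\eta$ is arbitrary, for all $i,j$,
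\[
\P\big(T^{(i)}(Q_0)>-\lambda+\eps,\ T^{(j)}(Q_3)<-\lambda-\eps\big)\longrightarrow0 .
\]
By Lemma~\ref{L:mass}(i), the same holds under $\P_N$ with any level in place of $-\lambda$. Tightness and a union bound over finitely many levels finish the proof.
\end{proof}

\section{Pivotal boxes}\label{S:piv}

This section contains two estimates which hold for all rules. A \emph{box of size} $\ell\in8\mathbb N$ is a set $B=\Lambda_\ell(z)$ with $z\in\frac\ell8\Z^2$. Its edges are those with an endpoint in its interior. Let $\cF_B$ be generated by the field off the interior of $B$ and by the marks of all other edges. We say that $B$ is \emph{pivotal} for an event if the states of the other edges do not determine it. This property is $\cF_B$-measurable, and so is
\[
W_B=1+\big(\osc_{\Lambda_{\ell/2}(z)}\fH_B\varphi\big)^4 .
\]

\begin{lemma}\label{L:piv}
Let $\varphi=\psi+\fh$ be a GFF in $U\subset\Lambda_{AR}$, and take a rule with $|\theta_e|\le A$ and any level. Let $V$ be a set whose $R$-neighbourhood $V'$ lies in $U$. Let $\cA$ be the event that two given sets, both disjoint from $V'$, are joined by an open path within a given region containing $V'$. Then for all $\ell\le cR$,
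\[
\sum_B\E\big[W_B;\,B\text{ is pivotal for }\cA\big]\le C(A)\big(1+(\osc_{V'}\fh)^4\big),
\]
where $B$ ranges over the boxes of size $\ell$ centred in $V$. The same holds for dual paths.
\end{lemma}
\begin{proof}
We treat open paths; for dual paths, reverse the signs of all shifts. Let $L$ be a large integer, and consider the sizes $\ell_j=L^j\ell$ which do not exceed $R/20$. Let $a_j$ be the above sum taken over boxes of size $\ell_j$ centred within $\ell_j$ of $V$. At the largest size there are at most $C(A,L)$ boxes, so the desired bound holds by \eqref{eq:osc}. It suffices to show that
\begin{equation}\label{eq:rec}
a_j\le C(A)+\tfrac12a_{j+1}.
\end{equation}
Call $B=\Lambda_{\ell_j}(z)$ \emph{good} if $W_B\le M$ and $X_{z,\ell_j}(\varphi-a)\le M$ for some $a\in\R$.

\emph{Good boxes.} Let $b=b_{z,\ell_j}$ and write $\varphi=\varphi^\perp+tb$, where $t=\cE(\varphi,b)/\cE(b)$. The variable $t$ is a centred Gaussian with variance in $[c,C]$, independent of $\varphi^\perp$. Given $\varphi^\perp$ and the marks, $\cA$ occurs when $t$ exceeds some threshold $t^*\in[-\infty,\infty]$.

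Suppose $B$ is good and pivotal. Then neither of the two circuits in the definition of $X$ can shield $B$, so the level is within $M+A$ of $a$. Adding $(2M+2A+1)b$ opens the first circuit and makes $\cA$ occur. Subtracting it closes the second circuit and prevents $\cA$. Since $|t|\le CM$, we get $|t^*|\le C(M+A)$. The density of $t$ is bounded from below on this range, so
\[
\P(B\text{ good and pivotal})\le C(M,A)\,\frac d{dv}\Big|_{v=0}\P(\varphi+vb\in\cA)=C(M,A)\,\E[\cE(\psi,b);\cA].
\]
The right side is linear in $b$, and it is non-negative whenever $b\ge0$. The sum of the bumps over all boxes is at most $Cb^*$, for some $b^*\ge0$ supported in $V'$ with $\cE(b^*)\le C(A)$. Good boxes therefore contribute at most $C(M,A)$ to $a_j$.

\emph{Bad boxes.} Let $B'=\Lambda_{\ell_{j+1}}(z')$ be the box of size $\ell_{j+1}$ whose centre is nearest to $z$. If $B$ is pivotal then so is $B'$, and each $B'$ arises from at most $CL^2$ boxes $B$. Given $\cF_{B'}$, write $\varphi=\psi'+\fH_{B'}\varphi$. Let $\omega$ be the oscillation which defines $W_{B'}=1+\omega^4$. By the gradient estimate, $\fH_{B'}\varphi$ oscillates by at most $C\omega/L$ on $\Lambda_{5\ell_j}(z)$. Thus
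\[
W_B\le8W_B(\psi')+CL^{-4}\omega^4,
\]
and $W_B(\psi')$ has moments bounded independently of $L$, by \eqref{eq:osc}.

If $\omega\le L$, Lemma~\ref{L:cell} shows that $B$ is bad with conditional probability tending to $0$ as $M\to\infty$. If $\omega>L$, we bound the conditional mean of $W_B(\psi')$ by $C\le CL^{-4}\omega^4$. In both cases
\[
\E[W_B;B\text{ bad}\mid\cF_{B'}]\le\big(CL^{-4}+\epsilon_L(M)\big)W_{B'},
\]
where $\epsilon_L(M)\to0$ as $M\to\infty$. Bad boxes thus contribute at most $CL^2(CL^{-4}+\epsilon_L(M))a_{j+1}$. Choosing first $L$ and then $M$ gives \eqref{eq:rec}.
\end{proof}

The second estimate transfers this bound to the bottleneck.

\begin{lemma}\label{L:neck}
Work under $\P^D_N$ with a rule such that $s_e>0$, and let $B=\Lambda_\ell(z)\subset NQ$. Let $Z\ge0$ be a function of $\cF_B$, of the marks, and of the increments of $\varphi$ in $\Lambda_{\ell/2}(z)$. For every interval $I$,
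\[
\E\big[Z;\ e^*\subset\Lambda_{\ell/2}(z),\ T\in I\big]\le C\int_I\E\big[Z;\ B\text{ is pivotal for the crossing at level }h\big]\,dh .
\]
\end{lemma}
\begin{proof}
Take $b\ge0$ equal to $1$ on $\Lambda_{\ell/2}(z)$, vanishing off the interior of $B$, and with $\cE(b)\le C$. Write $\varphi=\varphi^\perp+tb$ as above. Then $Z$ does not depend on $t$, and $t$ has a bounded density. The map $t\mapsto T$ is Lipschitz and non-decreasing, with derivative $1$ when $e^*\subset\Lambda_{\ell/2}(z)$. So the set of $t$ for which this happens with $T\in I$ has measure at most that of $I\cap(\inf_tT,\sup_tT)$. At every level in that interval, $B$ is pivotal.
\end{proof}

Fix a compact set $V_0\subset\mathrm{int}(Q)$ and a compact interval $I$, and let $\mathcal V=\{e^*/N\in V_0,\ T\in I\}$. Suppose that each box $B$ of size $\ell$ carries a variable $Z_B$ as in Lemma~\ref{L:neck}, with $\E[Z_B\mid\cF_B]\le\delta W_B$. Let $B^*$ be the box whose centre is nearest to $e^*$. The two lemmas give, for $\ell\le cN$,
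\begin{equation}\label{eq:neck}
\E[Z_{B^*};\mathcal V]\le C\delta ,
\end{equation}
where $C$ only depends on $D,Q,V_0,I$ and $\sup|\theta_e|$. Taking for $Z_B$ the sum of the marks in $\Lambda_{\ell/2}(z)$, with $\ell=8$, proves the last assertion of Proposition~\ref{P:ratio}.

\section{The environment of the bottleneck}\label{S:env}

It remains to prove \eqref{eq:ratio}. We show that every limit of the configuration seen from $e^*$ is a Gibbs state with many good scales (Lemma~\ref{L:limit}). We then show that all such states give the same mean to $F$ (Lemma~\ref{L:unique}). The key to the second step is the surgery of Lemma~\ref{L:surgery}.

\subsection{Gibbs states and good scales}
We use the loop representation of bond percolation. Open and dual-open edges are separated by non-crossing curves, the \emph{interfaces}. Each interface has a connected open side and a connected dual side. If we wire the vertical sides of $NQ$ and dual-wire its horizontal sides, one interface starts at each corner. An edge is pivotal exactly when the four interfaces starting next to it end at the four corners.

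The exterior of a pivotal box affects the interfaces inside it only through its \emph{pattern} $\pi$. This is the pairing, through the exterior, of the points where interfaces cross the boundary of the box, four of these points being linked to the corners instead. A given box has finitely many patterns.

Fix $s\in(0,1]$ and $e_0=\{(0,0),(1,0)\}$, and use the rule $(s,0)$ at level $0$. A \emph{configuration} consists of the field and of the marks of all edges other than $e_0$. Let $u,v$ be the values of $\varphi$ at the ends of $e_0$. Given the field, the density of $\tau_{e_0}$ at $0$, and the value of $F_{e_0}$ when $\tau_{e_0}=0$, are
\[
\mathsf p=\frac{2(u+v)}{s^2}\,e^{-2uv/s^2}\,1_{\{u,v>0\}},\qquad F=\frac{2uv}{s(u+v)} .
\]
A \emph{boundary state} for $\Lambda_m$ is a pair $\zeta=(\xi,\pi)$ of boundary values and a pattern. Let $P_\xi$ be the law of the marks and of the GFF in $\Lambda_m$ with boundary values $\xi$, and set
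\[
\sK_\zeta(\cB)=E_\xi\big[\mathsf p;\ e_0\text{ is pivotal for }\pi,\ \cB\big].
\]
Given the rest of the field, $u+v$ is a Gaussian of fixed variance, independent of $u-v$. So $\tau_{e_0}$ has a bounded conditional density, and
\begin{equation}\label{eq:Kbound}
\sK_\zeta(\cB)\le CP_\xi(\cB)\qquad\text{for }\cB\in\cF_{\Lambda_2}.
\end{equation}

A \emph{Gibbs state} is the law of a configuration on $\Z^2$ together with patterns $(\pi_m)_{m\ge2}$, subject to two conditions. First, $\pi_m$ is induced by $\pi_{m+1}$ and the edges in between. Second, given $\mathcal G_m=\sigma(\cF_{\Lambda_m},\pi_{m'}:m'\ge m)$, the configuration in $\Lambda_m$ has law proportional to $\sK_{\zeta_m}$, where $\zeta_m=(\varphi|_{\partial\Lambda_m},\pi_m)$.

We now define good scales. Fix $n\ge2$. Let $J(r)$ be the number of \emph{arcs} reaching $\partial\Lambda_r$, an arc being an interface followed from a point where it leaves $\Lambda_n$ until it returns to $\Lambda_n$. The function $J$ is non-increasing and at most $Cn$.

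Given parameters $\rho$ (small) and $M$ (large), let $r=20^k$ and $\ell=8\lceil\rho r\rceil$, with $k$ large in terms of $n$ and $\rho$. We use the cells of size $\ell$ centred in $\Lambda_{17r}\setminus\Lambda_{5r/2}$. Let $\mathbb M$ be the open annulus between $\partial\Lambda_{6r}$ and $\partial\Lambda_{12r}$. It separates the \emph{inner} configuration, on $\Lambda_{6r}$, from the \emph{outer} one. Write
\[
\varphi=\hin+\hout+\psi_{\mathbb M}.
\]
Here $\hin$ and $\hout$ are harmonic in $\mathbb M$. The function $\hin$ equals $\varphi$ on the inner side of $\mathbb M$ and $0$ on the outer side, and conversely for $\hout$. In (I1) and (O1) below, probabilities refer to a fresh zero-boundary GFF $\psi_{\mathbb M}$ in $\mathbb M$ and fresh marks there. The event $\cI_k$ requires:
\begin{enumerate}[label=(I\arabic*)]
\item $|\hin|\le M$ off $\Lambda_{8r}$, and with probability at least $\frac34$, $X_{z,\ell}(\hin+\psi_{\mathbb M})\le M$ for all cells centred in $\Lambda_{9r}$;
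\item the four interfaces from $e_0$ reach $\partial\Lambda_{6r}$, and $J(r)=J(6r)$;
\item for some $r'\in[3r,4r]$, no box $\Lambda_{100\ell}(z)$ with $z\in\partial\Lambda_{r'}$ meets two of these $J(6r)$ arcs, stopped on $\partial\Lambda_{6r}$.
\end{enumerate}
The event $\cO_k$ requires:
\begin{enumerate}[label=(O\arabic*)]
\item $|\hout|\le M$ on $\Lambda_{10r}$, and with probability at least $\frac34$, $X_{z,\ell}(\hout+\psi_{\mathbb M})\le M$ for all cells centred off $\Lambda_{9r}$;
\item the four interfaces from the corners reach $\Lambda_{12r}$, and for some $r''\in[15r,16r]$, no box $\Lambda_{100\ell}(z)$ with $z\in\partial\Lambda_{r''}$ meets two of them, stopped on $\partial\Lambda_{12r}$.
\end{enumerate}
Thus $\cI_k$ depends only on the inner configuration, and $\cO_k$ only on the outer configuration and $\pi_{20r}$. The proof of Lemma~\ref{L:limit} will fix $\rho$ and $M$ as functions of $n$ alone. A Gibbs state is \emph{regular} if for every $n$, almost surely,
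\begin{equation}\label{eq:reg}
\liminf_{K\to\infty}\frac1K\,\#\{k\le K:\ \cI_k\cap\cO_k\text{ occurs}\}\ge\frac9{10}.
\end{equation}

Consider rules as in \eqref{eq:ratio}. Map $e^*$ to $e_0$ by a translation and, if needed, a rotation, and add $\theta_{e^*}-T$ to the field. Let $\mu_N$ be the joint law, restricted to $\mathcal V$, of $y=e^*/N$, of $T$, and of the resulting configuration and patterns.

\begin{lemma}\label{L:limit}
The measures $\mu_N$ are tight. Under any subsequential limit $\mu$, the conditional law given $(y,T)$ is almost surely a regular Gibbs state with parameter $s(y)$.
\end{lemma}

\begin{lemma}\label{L:unique}
For each $s$, all regular Gibbs states under which $F$ is integrable give the same mean to $F$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P:ratio}]
Let $\varkappa(s)$ be this common mean, whenever such a state exists. It is positive because $F>0$ almost surely. The variables $F_{e^*}$ are bounded in $L^2$ on $\mathcal V$, so their means pass to the limit. By the two lemmas, $F$ has conditional mean $\varkappa(s(y))$ given $(y,T)$ under any limit $\mu$. This yields \eqref{eq:ratio}, once we know that $\varkappa$ is everywhere defined and continuous.

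To check this, let $s$ be constant, and take $Q_1,Q_2,f$ as in \eqref{eq:loc}. Let $b\in C_c^\infty(\mathrm{int}\,Q)$ take values in $[0,1]$ and equal $1$ on $Q_1\cup Q_2$, and put $\theta=Mf+tb$. By \eqref{eq:loc} and tightness, we can choose $A$ and then $M$, independently of $s$, so that the following has probability at least $\frac12$: $T\le-1$ at $t=-A$, and $T\ge1$ at $t=A$. Let $\Psi\ge0$ equal $1$ on $\mathrm{supp}(b)\times[-1,1]$. Since $\partial_tT=b(e^*/N)$, we get $\int_{-A}^A\E[\Psi]\,dt\ge1$. So for each large $N$ there is $t_N\in[-A,A]$ with $\E[\Psi]\ge1/(2A)$.

Along a subsequence on which $t_N$ converges, the limit $\mu$ is non-zero. Hence $\varkappa(s)$ is defined and equals $\lim\E[\Psi F_{e^*}]/\E[\Psi]$, which is bounded uniformly in $s$. If $s_j\to s>0$, choose $N_j\to\infty$ such that this ratio for $s_j$ is within $1/j$ of $\varkappa(s_j)$. The corresponding rules converge uniformly along subsequences, so the ratios tend to $\varkappa(s)$. Thus $\varkappa$ is continuous.
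\end{proof}

\subsection{Proof of Lemma~\ref{L:limit}}
\emph{Step 1: tightness and the Gibbs property.} Apply \eqref{eq:neck} with $Z_B$ the sum of the marks and absolute increments in the central half of $B$. This shows that marks and increments are tight in any fixed box around $e^*$. The recentred field satisfies $0\le u\wedge v\le\sqrt{Y_{e^*}}$, so $\mu_N$ is tight.

Fix $m$. We have $e^*=e$ and $T=h$ exactly when $\tau_e=h$ and $e$ is pivotal at level $h$. By the Markov property, the restriction of $\mu_N$ to $\Lambda_m$ is therefore $\int\beta_N(dy,dh,d\zeta)\,\sK^{N,y}_\zeta$. Here $\beta_N$ is obtained by summing over $e$, and integrating over $h\in I$, the law of the recentred boundary state on the event that the box of radius $m$ around $e$ is pivotal at level $h$. The kernel $\sK^{N,y}$ is defined like $\sK$, but with the rule $(s_{e'},\theta_{e'}-\theta_e)$.

By Lemma~\ref{L:piv}, $\beta_N$ has mass at most $Cm^2$. The rule near $e$ converges to $(s(y),0)$. Under $P_\xi$, almost surely no edge of $\Lambda_m$ has height exactly $0$. By dominated convergence, the integral of a compactly supported continuous function against the kernel is continuous in $\xi$ and in the rule. Taking a vague limit $\beta$ of $\beta_N$, we obtain
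\begin{equation}\label{eq:rep}
\mu=\int\beta(dy,dh,d\zeta)\,\sK_\zeta\quad\text{on }\Lambda_m,\qquad|\beta|\le Cm^2,
\end{equation}
where $\sK$ has parameter $s(y)$. As $m$ is arbitrary, the Markov property of $P_\xi$ gives the Gibbs property conditionally on $(y,T)$.

\emph{Step 2: harmonic oscillations.} Let $\fh_k$ be the harmonic extension of $\varphi$ into the $k$-th annulus $\Lambda_{20r}\setminus\Lambda_r$, and let $O_k$ be its oscillation on $\Lambda_{19r}\setminus\Lambda_{2r}$. The annuli are disjoint. So by \eqref{eq:osc}, the seminorm $\sum_{k\le K}O_k$ is at most $C(K\cE)^{1/2}$, and has mean at most $CK$ for a zero-boundary GFF.

Let $B=\Lambda_{\ell'}(z)$ be a box of size $\ell'=8\cdot20^{K+1}$. Let $Z_B$ be the indicator that this sum, centred at some point of $\Lambda_{\ell'/8}(z)$, exceeds $tK$. If $W_B\le K^2$, the gradient estimate shows that $\fH_B\varphi$ contributes at most $C\sqrt K$ to the sum. By Gaussian concentration and a union bound, for a large absolute constant $t$,
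\[
\E[Z_B\mid\cF_B]\le1_{\{W_B>K^2\}}+C\ell'^2e^{-c(t-C)^2K}\le CK^{-2}W_B .
\]
Hence \eqref{eq:neck} gives $\mu(\sum_{k\le K}O_k>tK)\le CK^{-2}$. Put $K_0=20t$. Then $\mu$-almost surely, for all large $K$, at most $K/20$ of the scales $k\le K$ have $O_k>K_0$.

\emph{Step 3: three bad events.} Work under $P_\xi$ in $\Lambda_m$, $m=20^{K+1}$, with a fixed pattern. Condition on the field on all the squares $\partial\Lambda_{20^k}$. The annuli then carry independent GFFs with means $\fh_k$. Fix $p>0$, and consider a scale with $O_k\le K_0$.

The annulus $\Lambda_r\setminus\Lambda_n$ is crossed by at most $Cn$ open or dual clusters. For each pair of the same type, consider the event that they are joined in $\Lambda_{6r}\setminus\Lambda_n$. Let $\cB_k^{\rm in}$ be the event that more than $c_0/\rho$ boxes of size $200\ell$, centred in $\Lambda_{9r/2}\setminus\Lambda_{5r/2}$, are pivotal for at least one of these events. Here $c_0$ is a small absolute constant. Given the configuration in $\Lambda_r$, Lemma~\ref{L:piv} bounds the mean number of such boxes by $C(n)$. So $\cB_k^{\rm in}$ has conditional probability at most $p$ if $\rho$ is small.

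Off $\cB_k^{\rm in}$, (I2) implies (I3). Indeed, the $J(6r)\ge4$ arcs cut $\Lambda_{6r}\setminus\Lambda_n$ into sectors, and any two arcs together border at least three sectors. If two arcs meet a box, then two sides of the same type, lying in different sectors, also reach it. These sides are not joined, so any slightly larger box is pivotal for joining them. Each pivotal box excludes only $O(\ell)$ values of $r'$, so some value remains.

Define $\cB_k^{\rm out}$ similarly, with boxes centred in $\Lambda_{17r}\setminus\Lambda_{14r}$ and two events: an open left-right crossing, and a dual top-bottom crossing, using no edge of $\Lambda_{12r}$. Given the configuration off $\Lambda_{20r}$, it has probability at most $p$ if $\rho$ is small. Suppose $e_0$ is pivotal. Then neither crossing exists. Any two interfaces from the corners together border the clusters of two opposite sides. So a box met by both is, after slight enlargement, pivotal for one of the two crossings. Hence (O2) holds off $\cB_k^{\rm out}$.

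Finally, let $\cB_k^{\rm f}$ be the event that (I1) or (O1) fails, while the $k$-th annulus contains neither an open nor a dual circuit around the origin. By Lemma~\ref{L:cell}, there is $K_1$ such that one of these circuits exists with probability at least $1-p$ if $|\fh_k|>K_1$ somewhere in $\Lambda_{19r}\setminus\Lambda_{2r}$. Otherwise, the maximum of $X_{z,\ell}(\varphi)$ over the $O(\rho^{-2})$ cells is tight.

The suprema of $|\hin|$ off $\Lambda_{8r}$ and of $|\hout|$ on $\Lambda_{10r}$ are then tight as well. Indeed, by Beurling's estimate, harmonic measure seen from distance $r$ gives mass at most $C(d/r)^{1/2}$ to balls of radius $d$. So these functions have bounded second moments at such points, and the mean value inequality and the maximum principle apply.

It follows that $X_{z,\ell}(\varphi-\hout)$ is tight over the cells in (I1), and $X_{z,\ell}(\varphi-\hin)$ over the cells in (O1). By Markov's inequality, $\cB_k^{\rm f}$ has probability at most $p$ once $M$ is large.

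\emph{Step 4: counting.} Reveal the annuli from the inside out for $\cB^{\rm in}$ and $\cB^{\rm f}$, and from the outside in for $\cB^{\rm out}$. For each of the three families, the probability that it occurs at more than $K/60$ scales with $O_k\le K_0$ is at most $2^Kp^{K/60}$. All these events belong to $\cF_{\Lambda_2}$. By \eqref{eq:Kbound} and \eqref{eq:rep}, their $\mu$-measure is at most $C\,400^K2^Kp^{K/60}$. We fix $p$ so that this is summable, and this fixes $\rho$ and $M$.

Under $\mu$, the edge $e_0$ is pivotal for every $\pi_m$. So there are no circuits around the origin in these annuli, and (I2) holds for all large $k$ because $J$ is eventually constant. With Step 2 and the Borel--Cantelli lemma, this gives \eqref{eq:reg}. The property is almost sure, so it survives conditioning on $(y,T)$. \qed

\subsection{Surgery}
The next lemma says that, at a good scale, any inner configuration can be reconnected to any outer configuration at a bounded cost.

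\begin{lemma}\label{L:surgery}
Fix $n$, and let $k$ be large and $r=20^k$. There is a finite measure $\nu_k$ on inner configurations, and for each boundary state $\zeta$ of $\Lambda_{20r}$ a number $\alpha(\zeta)\ge0$, such that for all events $\cB$ depending on the configuration in $\Lambda_r$,
\begin{equation}\label{eq:surg}
c\,\sK_\zeta(\cB\cap\cI_k\cap\cO_k)\le\alpha(\zeta)\nu_k(\cB)\le C\,\sK_\zeta(\cB).
\end{equation}
If $\cB\subset\{J(r)>4\}$, the last term can be replaced by $C\,\sK_\zeta(\cB\cap\{J(6r)<J(r)\})$. The constants only depend on $n$.
\end{lemma}
\begin{proof}
Let $P^0$ be the law of the inner configuration for the GFF vanishing on $\partial\Lambda_{12r}$. Under $P_\xi$, given the outer configuration, the inner one has density
\[
\mathcal Z^{-1}\exp\{-\cE_{\mathbb M}(\hin,\hout)\}
\]
with respect to $P^0$. The normalisation $\mathcal Z$ depends only on the outer configuration, and $\mathcal Z\ge1$ by Jensen's inequality. By Green's formula, the cross energy is a sum over the edges leaving $\Lambda_{9r}$, of products of one of the two functions with an increment of the other. On $\cI_k\cap\cO_k$, both functions are bounded by $M$ on $\Lambda_{10r}\setminus\Lambda_{8r}$. The gradient estimate thus bounds the cross energy by $CM^2$. With $\nu_k=E^0[\mathsf p;\cI_k\cap\,\cdot\,]$ and $\alpha=E_\xi[\mathcal Z^{-1};\cO_k]$, we get
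\begin{equation}\label{eq:fact}
c\,\alpha\,\nu_k(\cB)\le E_\xi[\mathsf p;\cB\cap\cI_k\cap\cO_k]\le C\alpha\,\nu_k(\cB).
\end{equation}
This proves the first inequality in \eqref{eq:surg}.

For the second, condition on inner and outer configurations in $\cI_k\cap\cO_k$. By (I1), (O1) and Lemma~\ref{L:cell}, the event $\mathcal N$ that $X_{z,\ell}(\varphi)\le M_1:=CM$ for all cells has conditional probability at least $\frac12$. Assume that it occurs.

Follow the four interfaces from $e_0$ until they hit $\partial\Lambda_{r'}$, at tips $q_1,\dots,q_4$ listed in cyclic order. Keep the open side of the first and third, and the dual side of the second and fourth. With a suitable labelling, this gives four alternating arms issued from the two ends of $e_0$ and the two ends of its dual edge. By (I2), each of these interfaces stays in $\Lambda_r$ until its last exit from $\Lambda_n$, after which it is one of the arcs in (I3). So each arm avoids the $99\ell$-neighbourhoods of the other tips.

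Likewise, follow the interfaces from the corners until they hit $\partial\Lambda_{r''}$, at tips $p_1,\dots,p_4$. Keeping one side of each gives four alternating arms issued from the four sides of the rectangle. We label them so that $p_i$ and $q_i$ have the same type and the cyclic orders agree. By (O2), each of these arms also avoids the $99\ell$-neighbourhoods of the other tips.

Join $q_i$ to $p_i$ by a chain of neighbouring cells. Since $\rho$ is small, we can choose the four chains so that their $5\ell$-neighbourhoods are disjoint, and meet $\Lambda_{r'}$ and the exterior of $\Lambda_{r''}$ only within $20\ell$ of their own tips. Let $f=\sum\pm b_{z,\ell}$, where the sum is over the cells of the chains, with sign $+$ for $i=1,3$ and $-$ for $i=2,4$.

Add $(M_1+1)f$ to the field. No arm is damaged, since $f\ge0$ near the open arms and $f\le0$ near the dual arms. Chains $1$ and $3$ now carry open nets, and chains $2$ and $4$ closed nets. Each net joins the inner arm to the outer arm with the same label. Therefore $e_0$ is pivotal for the shifted field.

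The function $f$ belongs to a deterministic list of at most $3^{C/\rho^2}$ functions. Each of them vanishes on $\Lambda_{2r}$ and off $\Lambda_{18r}$, has bounded energy, and satisfies $|\cE(\varphi,f)|\le C(n)$ on $\mathcal N$. The shift therefore leaves $\mathsf p$ and $\cB$ unchanged, and \eqref{eq:CM} bounds its cost by a constant. Summing over the list,
\[
\tfrac12E_\xi[\mathsf p;\cB\cap\cI_k\cap\cO_k]\le E_\xi[\mathsf p;\cB\cap\cI_k\cap\cO_k\cap\mathcal N]\le C\,\sK_\zeta(\cB).
\]
With \eqref{eq:fact}, this proves \eqref{eq:surg}.

Suppose now that $J(r)>4$. Stop all $J(r)$ arcs on $\partial\Lambda_{r'}$ and follow them backwards. Four of them lead to $e_0$. By (I2), the others are joined in pairs, and form disjoint curves in $\Lambda_{r'}$ with both tips on $\partial\Lambda_{r'}$. Each such curve cuts off a region which does not contain $e_0$. Choose an innermost one, $\Gamma$. No other tip lies between its two tips.

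Say that the side of $\Gamma$ facing $e_0$ is open; the other case is symmetric. We add a fifth chain, with sign $+$, which joins the two tips of $\Gamma$ and runs just outside $\partial\Lambda_{r'}$ between them. By (I3), it can be kept away from the other chains and from the four arms, and the other chains avoid $\Gamma$.

After the shift, $e_0$ is pivotal as before. In addition, the open side of $\Gamma$ and the new net form an open circuit in $\Lambda_{5r}$, which surrounds the part of the dual side of $\Gamma$ lying in $\Lambda_r$. The two corresponding arcs still reach $\partial\Lambda_r$, but they can no longer reach $\partial\Lambda_{6r}$. So $J(6r)<J(r)$ for the shifted field, and we conclude as above.
\end{proof}

\subsection{Proof of Lemma~\ref{L:unique}}
Let $\mu$ be a regular Gibbs state. We first show that its patterns are functions of the configuration. Fix $n$, and integrate the last assertion of Lemma~\ref{L:surgery} over $\zeta_{20r}$. With $r=20^k$, this gives
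\[
\mu\big(\{J(r)>4\}\cap\cI_k\cap\cO_k\big)\le C\mu\big(J(20r)<J(r)\big).
\]
The right side is summable in $k$, since $J$ decreases at most $Cn$ times. By \eqref{eq:reg}, $J(\infty)=4$ almost surely. So exactly four arcs leaving $\Lambda_n$ are infinite, and all others return to $\Lambda_n$. The finite arcs give the pairing in $\pi_n$, and the four infinite ones give the points linked to the corners. Hence $\pi_n$ is almost surely a fixed function of the configuration.

Next, we show that two regular Gibbs states $\mu,\mu'$ with the same $s$ are never mutually singular. Take $n=2$. By \eqref{eq:reg} and Fatou's lemma, there are infinitely many $k$ for which $\cI_k\cap\cO_k$ has probability at least $\frac12$ under both. Fix such a $k$, and let $\bar\alpha$ be the $\mu$-mean of $\alpha(\zeta)/|\sK_\zeta|$. Integrating \eqref{eq:surg} gives $\bar\alpha|\nu_k|\ge c$, and $\mu(\cB)\ge c\,\bar\alpha\,\nu_k(\cB)$ for all events $\cB$ in $\Lambda_r$. Thus $\mu\ge c\,\nu_k/|\nu_k|$ on $\Lambda_r$, and the same holds for $\mu'$.

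The total variation distance between the laws of the two configurations is therefore at most $1-c$ on every finite box, and hence on $\Z^2$. By the first paragraph, $\mu$ and $\mu'$ are not singular.

Finally, suppose that $F$ is integrable under $\mu$ and $\mu'$, and let
\[
F_\infty=\limsup_{m\to\infty}\ \sK_{\zeta_m}(F)/|\sK_{\zeta_m}| .
\]
By reverse martingale convergence, under either measure this is the conditional mean of $F$ given $\bigcap_m\mathcal G_m$. Suppose that $F_\infty$ is not constant under $\frac12(\mu+\mu')$. Condition this measure on $\{F_\infty>t\}$ and on $\{F_\infty\le t\}$, for a suitable $t$. Conditioning on an event of $\bigcap_m\mathcal G_m$ preserves the Gibbs property, and it preserves \eqref{eq:reg}. We would obtain two mutually singular regular Gibbs states, which is impossible. So $F_\infty$ is constant, and $\mu(F)=\mu'(F)$. \qed

\end{document}
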